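\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Convex interfaces overturn in the 3D stable Muskat problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the 3D stable Muskat problem has smooth, radial, convex, Lipschitz initial data for which the interface cannot remain a graph. The result holds for weak solutions, with no assumption of regularity or symmetry, and for a whole $L^\infty$ neighborhood of the data. More generally, if the slope of a profile jumps across a level curve at a point of curvature $\kappa\neq0$, then for any $T>4\pi/|\kappa|$ its large multiples have no graph solution on $[0,T]$. The proof rests on a linear a priori estimate, valid for graphs of any slope, and on the fact that the flow along a curved vertical wall turns a jump of the slope into a logarithm of the wrong sign.
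\end{abstract}

\maketitle

\section{Introduction}

The Muskat problem \cite{Mus} describes two immiscible incompressible fluids moving through a porous medium. We consider two fluids of equal viscosity in $\R^3$ and write $X=(x,z)\in\R^2\times\R$. With the physical constants equal to $1$, conservation of mass and Darcy's law read
\begin{equation}\label{ipm}
\partial_t\rho+\nabla\cdot(\rho u)=0,\qquad u=-\nabla p-\rho e_3,\qquad \nabla\cdot u=0.
\end{equation}
Adding a constant to $\rho$ only changes the pressure, so we take $\rho=\frac12$ in the heavy fluid and $\rho=-\frac12$ in the light one. In the stable regime the heavy fluid occupies a subgraph $\{z<f(x,t)\}$, and $f$ solves the contour equation (see \cite{CG,Cam3})
\begin{equation}\tag{$\mathcal M$}\label{M}
\partial_tf(x,t)=\frac1{4\pi}\,P.V.\int_{\R^2}\frac{f(y,t)-f(x,t)-\nabla f(x,t)\cdot(y-x)}{\big(|x-y|^2+(f(x,t)-f(y,t))^2\big)^{3/2}}\,dy .
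\end{equation}
This equation is invariant under $f\mapsto\lambda f(\cdot/\lambda,\cdot/\lambda)$, which leaves the slope unchanged.

Local well-posedness in $H^k(\R^2)$, $k\ge4$, is due to C\'ordoba and Gancedo \cite{CG}. Global solutions exist when a critical norm is small or of moderate size: see \cite{CCGRS,Cam3} for the Wiener and Lipschitz norms. C\'ordoba and Lazar \cite{CL} developed a 2D theory for data that are small in $\dot H^{3/2}$ but may have large slope. It was extended to 3D in \cite{GL,AN3} and to the endpoint space in \cite{AN2}. Self-similar solutions starting from small corners and cones are constructed in \cite{GGNP,Na}.

Large data behave differently. Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez \cite{CCFGL} found 2D graphs that turn over in finite time. Such solutions may later lose their regularity \cite{CCFG} or return to the stable regime \cite{CGZ}. On the other hand, a condition on the shape can replace smallness: in 2D, monotone data of any slope have global solutions \cite{DLL,Cam2}. In the one-phase problem, periodic Lipschitz graphs remain graphs for all time \cite{DGN}.

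It is therefore natural to ask which shapes of large interfaces are safe. In 3D the first candidates are convex graphs and radial graphs, since both classes contain the circular cones. The examples of \cite{CCFGL} belong to neither class. We show that the two conditions, even taken together, do not prevent overturning. It is enough to increase the slope of a steep circular cone by an arbitrarily small fraction outside a disc.

The mechanism is three-dimensional. Near one of its level curves $\Gamma$, a steep graph is close to the vertical cylinder $\Gamma\times\R$, which is a stationary interface. Let $\nu$ be the inclination of the interface away from the vertical, so that being a graph means $\nu\ge0$. At high vertical frequencies the linearized flow is
\begin{equation}\label{model}
\partial_t\nu=\frac\kappa4\,\mathcal H\nu,
\end{equation}
where $\kappa$ is the curvature of $\Gamma$ and $\mathcal H$ is the Hilbert transform in $z$. Since $\mathcal H^2=-1$, a jump of $\nu$ generates a logarithm with coefficient proportional to $\sin(\kappa t/4)$. For a convex graph this logarithm is positive at first. After the time $4\pi/\kappa$ it is negative, and it dominates every bounded term.

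To make this argument rigorous we never construct the solution. We assume that a graph solution exists, and use the graph property itself to control it: the measure $-\partial_z\rho$ is nonnegative, and its weighted mass obeys a linear Gr\"onwall inequality. The logarithm is then detected by a single test function.

Two ingredients are borrowed. The coefficient $\kappa/4$ in \eqref{model} comes from the principal symbol of the Neumann--Poincar\'e operator, computed in \cite{Miy,MR}; see \cite{FK} for surfaces of revolution. We prove directly the kernel estimate that we need. The rotation generated by the Hilbert transform is familiar from the Burgers--Hilbert equation \cite{BH}, and its unboundedness on $L^\infty$ drives the ill-posedness results of \cite{EM}.

The scope of the result should be stated clearly. The main open question on large Lipschitz solutions is whether a bounded slope alone prevents singularities; in 2D this is known if the slope is also uniformly continuous \cite{CGSV}. We do not settle that question. Nor do we decide whether convex graphs can overturn in 2D, where vertical walls are flat and the term \eqref{model} is absent.

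Section 2 contains the statements, and Section 3 the notation and the basic kernel bounds. In Section 4 we rewrite the equation in terms of $-\partial_z\rho$. The a priori estimates are in Section 5 and the test function is built in Section 6. The theorems are proved in Section 7.

\section{Main results}

We first specify the class of solutions. For a measurable function $f:\R^2\to\R$, set
\[
\rho_f=\mathbf 1_{\{z<f(x)\}}-\tfrac12,\qquad \la\mu_f,\Theta\ra=\int_{\R^2}\Theta(x,f(x))\,dx ,
\]
so that $\mu_f=-\partial_z\rho_f\geq 0$. Let $K(X)=-X/(4\pi|X|^3)$, which satisfies $\nabla\cdot K=-\delta_0$. Fix a smooth radial probability density $\omega$ supported in the unit ball, and let $K_1=\omega*K$. Then $K_1$ is smooth and equals $K$ outside the unit ball. Define
\begin{equation}\label{G}
G_f(X)=\int\big(K(X-Y)-K_1(-Y)\big)\,d\mu_f(Y).
\end{equation}
By Lemma \ref{LG} below, $G_f$ is locally integrable for every $f$. It is a gradient and $\nabla\cdot G_f=\partial_z\rho_f$. Hence, for any constant vector $c$, the field $u=G_f+c-\rho_fe_3$ is divergence free and satisfies Darcy's law. Since $\rho_f^2=\frac14$, we have $\nabla\cdot(\rho_fu)=\nabla\cdot(\rho_f(G_f+c))$. This leads to the following weak form of \eqref{ipm}.

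\begin{definition}\label{def}
A measurable function $f:\R^2\times[0,T]\to\R$ is a \emph{graph solution} on $[0,T]$ with datum $f_0=f(\cdot,0)$ if there is $c\in L^1([0,T];\R^3)$ such that
\begin{equation}\label{weak}
\int\rho_{f(t)}\,\phi\,dX=\int\rho_{f_0}\,\phi\,dX+\int_0^t\!\!\int\rho_{f(\tau)}\big(G_{f(\tau)}+c(\tau)\big)\cdot\nabla\phi\,dX\,d\tau
\end{equation}
for all $\phi\in C_c^\infty(\R^3)$ and all $t\in[0,T]$.
\end{definition}

No regularity, growth condition or symmetry is imposed on $f$. The vector $c(t)$ allows for any choice of frame. Classical solutions of \eqref{M} are graph solutions, by Proposition \ref{form}. Our main result concerns the convex radial profiles
\[
g_\theta(x)=|x|-1+\theta\,(|x|-1)_+,\qquad\theta>0 .
\]

\begin{theorem}\label{convex}
Let $\theta>0$ and $T>4\pi$. There exist $\eps>0$ and $A_0>0$ with the following property. If $A\ge A_0$ and $\|f_0-Ag_\theta\|_{L^\infty}\le\eps$, then there is no graph solution on $[0,T]$ with datum $f_0$.

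In particular, there is a $C^\infty$, radial, convex, Lipschitz datum with no graph solution on $[0,T]$.
\end{theorem}

\begin{remark}
The number $\theta$ may be arbitrarily small, and $Ag_\theta$ differs from the cone $A(|x|-1)$ by $\theta A$ in the Lipschitz seminorm. By scaling, the time $T$ can be made arbitrarily short without changing the slope.
\end{remark}

Theorem \ref{convex} is a case of a general criterion. Let $D\subset\R^2$ be the interior of a $C^\infty$ Jordan curve $\Gamma$, with outer normal $n$ and curvature $\kappa$ (so $\kappa=1$ for the unit disc). We call a continuous function $g:\R^2\to\R$ a \emph{profile over} $\Gamma$ if:
\begin{itemize}
\item $g<0$ in $D$, $g>0$ outside $\overline D$, and $\liminf_{|x|\to\infty}g(x)>0$;
\item near $\Gamma$, $g$ is $C^1$ up to $\Gamma$ from each side, and the values $a_-$ and $a_+$ of $\partial_ng$ on $\Gamma$, from inside and from outside respectively, are positive.
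\end{itemize}

\begin{theorem}\label{crease}
Let $g$ be a profile over $\Gamma$ and let $T>0$. Assume that at some point $p\in\Gamma$,
\begin{equation}\label{sign}
\big(a_+(p)-a_-(p)\big)\sin\frac{\kappa(p)T}4<0 .
\end{equation}
Then there exist $\eps>0$ and $A_0>0$ such that, if $A\geq A_0$ and $\|f_0-Ag\|_{L^\infty}\le\eps$, there is no graph solution on $[0,T]$ with datum $f_0$.
\end{theorem}

\begin{remark}
Suppose that $a_+(p)\ne a_-(p)$ and $\kappa(p)\ne0$. If $(a_+-a_-)\kappa<0$ at $p$, then \eqref{sign} holds for all small $T$. Otherwise it holds for $4\pi<|\kappa(p)|T<8\pi$. In both cases the conclusion holds for every $T>4\pi/|\kappa(p)|$. For instance, let $g_0$ be any smooth convex function that tends to $+\infty$ at infinity and has a negative minimum. Then the theorem applies to the convex function $g_0+\theta(g_0)_+$, for every $\theta>0$.
\end{remark}

The same phenomenon occurs for solutions of finite energy.

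\begin{corollary}\label{finite}
Let $T>4\pi$ and $R>1$. There is $f_0\in C_c^\infty(\R^2)$, radial, nondecreasing in $|x|$ and convex on $\{|x|\le R\}$, with no graph solution on $[0,T]$. The classical solution of \eqref{M} with this datum breaks down no later than $T$, and it cannot be continued up to time $T$ as a graph solution.
\end{corollary}

\begin{remark}
We do not identify the first singularity of the classical solution. What we prove is that, whatever happens at that time, no continuation remains a graph up to time $T$. We do not claim that the constant $4\pi$ is optimal.
\end{remark}

\section{Functional setting}

We write $\la X\ra=(1+|X|^2)^{1/2}$, and $B_R$ is the ball of radius $R$ about the origin of $\R^3$. The notation $a\lesssim b$ means $a\le Cb$. The quantity that controls everything is the weighted mass
\[
M(f)=\la\mu_f,w\ra,\qquad w(X)=\la X\ra^{-3}.
\]
For every $f$ we have $M(f)\le\int_{\R^2}\la x\ra^{-3}dx=2\pi$. It is small when the graph is nearly vertical in a large region around the origin.

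\begin{lemma}\label{LG}
For every measurable $f$ and every $R\geq1$,
\begin{equation}\label{Gbounds}
\int|G_f|\,\la X\ra^{-5}dX\le C\,M(f),\qquad \|G_f\|_{L^{4/3}(B_R)}\le C_R\,M(f),\qquad\|\nabla(\omega*G_f)\|_{L^\infty}\le C .
\end{equation}
\end{lemma}

\begin{proof}
For the first bound it suffices to show that
\[
J(Y)=\int|K(X-Y)-K_1(-Y)|\,\la X\ra^{-5}dX\lesssim\la Y\ra^{-3}.
\]
The function $J$ is bounded for $|Y|\le2$. Let $|Y|>2$, so that $K_1(-Y)=K(-Y)$. Where $|X|\le|Y|/2$ we have
\begin{equation}\label{mvt}
|K(X-Y)-K(-Y)|\lesssim|X||Y|^{-3},
\end{equation}
and $|X|\la X\ra^{-5}$ is integrable. Where $|X|>|Y|/2$ we treat the two terms separately. The term $K(-Y)$, and the term $K(X-Y)$ on $\{|X-Y|\ge|Y|\}$, contribute at most $C|Y|^{-2}\int_{|X|>|Y|/2}\la X\ra^{-5}dX\lesssim|Y|^{-4}$. What remains is at most $C|Y|^{-5}\int_{B_{|Y|}}|K|\lesssim|Y|^{-4}$.

For the second bound, split $\mu_f$ at $|Y|=2R$. The inner part has mass at most $C_RM(f)$, and $K\in L^{4/3}_{loc}$. For the outer part use \eqref{mvt}.

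Finally, $|\nabla K_1(X)|\lesssim\la X\ra^{-3}$ gives $|\nabla(\omega*G_f)(X)|\lesssim\int_{\R^2}\la x-y\ra^{-3}dy$.
\end{proof}

We shall use a truncated Hilbert kernel. Fix an even function $\chi\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$, and set
\[
h=\frac1\pi\,P.V.\,\frac{\chi(z)}z .
\]
Its Fourier transform is smooth, has a Schwartz derivative, and tends to $\mp i$ at $\pm\infty$. Thus $\widehat h^{\,2}+1$ is a Schwartz function, and
\begin{equation}\label{hh}
m:=\delta_0+h*h\in C_c^\infty(\R).
\end{equation}
Let $\psi$ be a smooth even probability density supported in $[-1,1]$, and let $\psi_\eta=\eta^{-1}\psi(\cdot/\eta)$ for $0<\eta<1$. The function $h*\psi_\eta$ is smooth, odd and supported in $[-3,3]$. Uniformly in $\eta$,
\begin{equation}\label{order1}
\Big|\int\psi_\eta\,\phi\,dz\Big|+\Big|\int(h*\psi_\eta)\,\phi\,dz\Big|\lesssim\|\phi\|_{C^1([-3,3])},
\end{equation}
and
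\begin{equation}\label{log}
\int_0^\infty h*\psi_\eta\,dz=\int\psi_\eta(z')\int_{|z'|}^\infty\frac{\chi(z)}{\pi z}\,dz\,dz'=\frac1\pi\log\frac1\eta+O(1).
\end{equation}

\section{A weak formulation of the stable Muskat equation}

In this section we remove the vector $c(t)$ and write the equation satisfied by $\mu_f$. Along a solution we abbreviate $\rho=\rho_{f(t)}$, $\mu=\mu_{f(t)}$ and $G=G_{f(t)}$.

\begin{prop}\label{form}
\begin{enumerate}
\item Every solution $f\in C([0,T];H^4(\R^2))$ of \eqref{M} is a graph solution.
\item If $f_0$ has a graph solution on $[0,T]$, then it has one with $c=0$.
\item If $f$ is a graph solution with $c=0$, then for all $\Theta\in C_c^\infty([0,T]\times\R^3)$ and $t\in[0,T]$,
\begin{equation}\label{mueq}
\la\mu(t),\Theta(t)\ra=\la\mu(0),\Theta(0)\ra+\int_0^t\Big(\la\mu,\partial_\tau\Theta\ra+\int\rho\,G\cdot\nabla\partial_z\Theta\,dX\Big)d\tau .
\end{equation}
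\end{enumerate}
\end{prop}

\begin{proof}
(1) Since $f$ is bounded, the limit
\[
c(t)=\lim_{R\to\infty}\int_{|y|<R}K_1\big(-y,-f(y,t)\big)\,dy
\]
exists and is bounded in $t$. Indeed, for large $|y|$ the integrand is an odd function of $y$ plus $O(|y|^{-3})$. The field $V=G+c$ is then the gradient of a single layer potential, and it is divergence free off the graph. Let $V^\pm$ be its limits from above and below, and let $N=(-\nabla f,1)$. By the classical jump relations, $\frac12(V^++V^-)\cdot N$ is the right-hand side of \eqref{M}. Since $\rho=\mp\frac12$ above and below the graph,
\[
\partial_t\rho+\nabla\cdot(\rho V)=\Big(\partial_tf-\tfrac12(V^++V^-)\cdot N\Big)\mu=0 .
\]

(2) The field $\omega*G$ vanishes at $X=0$, and it is uniformly Lipschitz in $X$ by \eqref{Gbounds}. Hence the problem
\[
b'(t)=c(t)+(\omega*G_{f(t)})(b(t)),\qquad b(0)=0,
\]
has an absolutely continuous solution on $[0,T]$. Let $\tilde f(t)$ be the function whose graph is that of $f(t)$ translated by $-b(t)$. From \eqref{G},
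\[
G_{\tilde f(t)}(X)=G_{f(t)}(X+b)-(\omega*G_{f(t)})(b)=G_{f(t)}(X+b)+c-b' .
\]
By the product rule, \eqref{weak} extends to test functions that depend on time in an absolutely continuous way. Taking $\phi(X-b(t))$ shows that $\tilde f$ satisfies \eqref{weak} with $c=0$.

(3) We have $\la\mu,\Theta\ra=\int\rho\,\partial_z\Theta\,dX$, so it suffices to use the test function $\partial_z\Theta$.
\end{proof}

From now on all graph solutions have $c=0$.

\section{A priori estimates}

The factor $\rho$ in \eqref{mueq} is bounded and $G$ depends linearly on $\mu$. Since $\mu\geq0$, this gives a linear estimate, whatever the slope and the regularity of the solution.

\begin{lemma}\label{gronwall}
There is an absolute constant $C$ such that every graph solution satisfies $M(f(t))\le e^{Ct}M(f_0)$.
\end{lemma}

\begin{proof}
Use \eqref{mueq} with $\Theta=w(X)\chi(|X|/R)$. The second derivatives of this function are $O(\la X\ra^{-5})$ uniformly in $R\geq 1$. By \eqref{Gbounds}, letting $R\to\infty$,
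\[
M(f(t))\le M(f_0)+C\int_0^tM(f(\tau))\,d\tau .
\]
As $M\le2\pi$, Gr\"onwall's lemma applies.
\end{proof}

We now fix a profile $g$ over $\Gamma$ and a time $T$. There is $c_0>0$ such that
\begin{equation}\label{lower}
|g(x)|\ge c_0\min\{\operatorname{dist}(x,\Gamma),1\}.
\end{equation}
Let $\Sigma=\Gamma\times\R$, and let $\rho_*$ be equal to $-\frac12$ in $D\times\R$ and to $\frac12$ outside. Then $\nabla\rho_*=n\,dS$ on $\Sigma$, where $n$ is viewed as a horizontal vector. For $\Theta\in C_c^\infty(\R^3)$ define the continuous function
\[
\A\Theta(Y)=\int\rho_*(X)\,K(X-Y)\cdot\nabla\partial_z\Theta(X)\,dX .
\]
Because $\rho_*$ does not depend on $z$, we have $\int\rho_*\nabla\partial_z\Theta\,dX=0$. The term $K_1$ in \eqref{G} therefore drops out, and
\begin{equation}\label{dual}
\int\rho_*\,G_f\cdot\nabla\partial_z\Theta\,dX=\la\mu_f,\A\Theta\ra .
\end{equation}
Integrating by parts outside a small ball centered at $Y$ gives
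\begin{equation}\label{Aformula}
\A\Theta(Y)=\rho_*(Y)\,\partial_z\Theta(Y)+\K\partial_z\Theta(Y),\qquad
\K\Phi(Y)=\frac1{4\pi}\int_\Sigma\frac{(X-Y)\cdot n(X)}{|X-Y|^3}\,\Phi(X)\,dS(X).
\end{equation}
Here $\rho_*(Y)$ is understood as the limit of the means of $\rho_*$ over small spheres, so it is $0$ on $\Sigma$. For $Y\in\Sigma$ the kernel is $O(|X-Y|^{-1})$, and $\K$ is the Neumann--Poincar\'e operator of the cylinder.

The next lemma says that steep graph solutions follow the linearized flow around the cylinder.

\begin{lemma}\label{linear}
Let $A_j\to\infty$, and let $f_j$ be graph solutions on $[0,T]$ with $\|f_j(0)-A_jg\|_{L^\infty}\le1$. Write $\rho_j,\mu_j,G_j$ for the associated quantities. The following statements hold uniformly in $t\in[0,T]$.
\begin{enumerate}
\item $A_jM(f_j(t))\le C_0$, where $C_0$ depends only on $g$ and $T$.
\item For every $\Theta\in C_c^\infty([0,T]\times\R^3)$,
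\[
\la\mu_j(t),\Theta(t)\ra=\la\mu_j(0),\Theta(0)\ra+\int_0^t\la\mu_j,\partial_\tau\Theta+\A\Theta\ra\,d\tau+o(A_j^{-1}).
\]
The error depends on $\Theta$ only through the size of its support and its $C^2$ norm.
\item $A_j\,\mu_j(t)(E)\to0$ for every compact set $E\subset\R^3\setminus\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $M(f_j(0))\lesssim M(A_jg)$. Write $d=\operatorname{dist}(x,\Gamma)$. By \eqref{lower},
\[
M(Ag)\le\int_{\{d\le1\}}(1+c_0^2A^2d^2)^{-3/2}dx+\int_{\R^2}(1+|x|^2+c_0^2A^2)^{-3/2}dx\lesssim A^{-1}.
\]
Now apply Lemma \ref{gronwall}.

(2) By (1) and \eqref{Gbounds}, $\|G_j(t)\|_{L^{4/3}(B_R)}\le C_R/A_j$. Then \eqref{weak} shows that $\rho_j(t)-\rho_j(0)\to0$ in distributions, uniformly in $t$. Moreover $\rho_j(0)\to\rho_*$ almost everywhere. Hence $\rho_j(t)\to\rho_*$ weakly-$*$ in $L^\infty$, uniformly in $t$. Both densities take only the values $\pm\frac12$, so
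\[
|\rho_j-\rho_*|^4=2\rho_*(\rho_*-\rho_j).
\]
It follows that $\sup_t\|\rho_j(t)-\rho_*\|_{L^4(B_R)}\to0$. If $\Theta(t)$ is supported in $B_R$, H\"older's inequality gives
\[
\Big|\int(\rho_j-\rho_*)\,G_j\cdot\nabla\partial_z\Theta\,dX\Big|\le\|\Theta\|_{C^2}\|\rho_j-\rho_*\|_{L^4(B_R)}\|G_j\|_{L^{4/3}(B_R)}=o(A_j^{-1}).
\]
We conclude by \eqref{mueq} and \eqref{dual}.

(3) Choose $\zeta\in C_c^\infty(\R^3\setminus\Sigma)$ with $\zeta\ge\mathbf 1_E$. For fixed $t$, set
\[
\Theta(\tau,x,z)=\zeta\big(x,z+\rho_*(x)(t-\tau)\big).
\]
This function is smooth and vanishes near $\Sigma$. By \eqref{Aformula}, $\partial_\tau\Theta+\A\Theta=0$. By \eqref{lower}, the graph of $f_j(0)$ misses the support of $\Theta(0)$ for large $j$, uniformly in $t$. So (2) gives $\la\mu_j(t),\zeta\ra=o(A_j^{-1})$.
\end{proof}

\section{The rotation of a jump}

We now construct an approximate solution of $\partial_t\Theta+\A\Theta=0$ that concentrates on a level curve at the final time. The first step is to isolate the Hilbert transform in $\K\partial_z$.

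\begin{lemma}\label{kernel}
Let $\alpha\in C^\infty(\Gamma)$ and $\phi\in C_c^\infty(\R)$. For $y\in\Gamma$,
\begin{equation}\label{symbol}
\K\partial_z(\alpha\otimes\phi)(y,\cdot)=-\frac{\kappa(y)\alpha(y)}4\,h*\phi+r_\alpha(y,\cdot)*\phi ,
\end{equation}
where the convolutions are in $z$ and
\begin{equation}\label{rbound}
|r_\alpha(y,z)|+|(r_\alpha(y,\cdot)*h)(z)|\le C_\Gamma\|\alpha\|_{C^2}\la z\ra^{-4}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\|\alpha\|_{C^2}\le1$. Let $\ell$ be the length of $\Gamma$, and let $x(s)$, $|s|\le\ell/2$, be an arclength parametrization with $x(0)=y$. Set
\[
N(s)=\alpha(x(s))\,(x(s)-y)\cdot n(x(s)),\qquad q(s)=|x(s)-y|^2,\qquad P(q,z)=(q+z^2)^{-3/2}.
\]
The left-hand side of \eqref{symbol} equals $k*\phi'$, where
\[
k(z)=\frac1{4\pi}\int_{-\ell/2}^{\ell/2}N(s)\,P(q(s),z)\,ds .
\]
Let $\beta=\kappa(y)\alpha(y)$. Since $\Gamma$ is a smooth Jordan curve, uniformly in $y$ we have
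\[
N(s)=\tfrac12\beta s^2+\gamma s^3+O(s^4),\qquad q(s)=s^2+O(s^4),\qquad q(s)\gtrsim s^2,
\]
with $\gamma$ bounded and independent of $s$. For $i=1,2$,
\[
|\partial_z^iP|\lesssim|z|^{2-i}(q+z^2)^{-5/2},\qquad|\partial_q\partial_z^iP|\lesssim|z|^{2-i}(q+z^2)^{-7/2}.
\]
Consequently,
\[
\Big|N(s)\,\partial_z^iP(q(s),z)-\big(\tfrac12\beta s^2+\gamma s^3\big)\,\partial_z^iP(s^2,z)\Big|\lesssim\frac{|z|^{2-i}}{(s^2+z^2)^{1/2}} .
\]
The term with $\gamma$ is odd in $s$ and integrates to zero. In the term with $\beta$ we extend the integral to $s\in\R$, at the cost of $O(|z|^{2-i})$, and use
\[
\int_\R s^2\,\partial_zP(s^2,z)\,ds=-\frac2z,\qquad\int_\R s^2\,\partial_z^2P(s^2,z)\,ds=\frac2{z^2}.
\]
Define $r(z)=k'(z)+\frac{\beta}{4\pi}\frac{\chi(z)}z$ for $z\ne0$. We have shown that
\[
|r(z)|\lesssim|z|\log\frac2{|z|},\qquad|r'(z)|\lesssim\log\frac2{|z|}\qquad(0<|z|\le1).
\]
For $|z|\geq1$, differentiating under the integral gives $|r|+|r'|\lesssim|z|^{-4}$. Thus $r$ is continuous, and its $C^{1/2}$ norm on $[z-2,z+2]$ is $O(\la z\ra^{-4})$. Since
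\[
(r*h)(z)=\frac1\pi\int_0^2\big(r(z-z')-r(z+z')\big)\frac{\chi(z')}{z'}\,dz',
\]
the bound \eqref{rbound} holds with $r_\alpha(y,\cdot)=r$.

Finally, $k$ is even with at most a logarithmic singularity at $0$. Its distributional derivative is therefore the principal value of $k'$, which is $-\frac\beta4h+r$. This proves \eqref{symbol}.
\end{proof}

Fix $\alpha\in C^\infty(\Gamma)$ with $\alpha\ge0$. Set $\vartheta(y,t)=\kappa(y)(T-t)/4$, and define on $[0,T]\times\Sigma$
\begin{equation}\label{test}
\Theta_\eta(t,y,z)=\alpha(y)\Big(\cos\vartheta(y,t)\;\psi_\eta(z)-\sin\vartheta(y,t)\;(h*\psi_\eta)(z)\Big).
\end{equation}
Extend $\Theta_\eta$ to a tubular neighborhood of $\Sigma$ as a constant along normals. Then multiply it by a fixed nonnegative cutoff in the normal variable, equal to $1$ on $\Sigma$. We obtain $\Theta_\eta\in C_c^\infty([0,T]\times\R^3)$ with $\Theta_\eta(T)\ge0$. Its support lies in a ball $B_{R_0}$ that does not depend on $\eta$.

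\begin{lemma}\label{residual}
Let $F_\eta=\partial_t\Theta_\eta+\A\Theta_\eta$. There are constants $C_1$ and $C_2$, independent of $\eta\in(0,1)$, such that
\begin{equation}\label{Fbound}
|F_\eta(t,Y)|\le C_1w(Y)\qquad\text{if }Y\in\Sigma\text{ or }|Y|\ge2R_0,
\end{equation}
and
\begin{equation}\label{initial}
\lim_{A\to\infty}A\,\la\mu_{Ag},\Theta_\eta(0)\ra\le\frac{I}\pi\log\frac1\eta+C_2,\qquad
I=\int_\Gamma\alpha\,\frac{a_+-a_-}{a_+a_-}\,\sin\frac{\kappa T}4\,ds .
\end{equation}
\end{lemma}

\begin{proof}
On $\Sigma$ we have $\A\Theta_\eta=\K\partial_z\Theta_\eta$. By \eqref{test} and Lemma \ref{kernel},
\begin{align*}
\partial_t\Theta_\eta&=\frac{\kappa\alpha}4\big(\sin\vartheta\;\psi_\eta+\cos\vartheta\;h*\psi_\eta\big),\\
\K\partial_z\Theta_\eta&=-\frac{\kappa\alpha}4\big(\cos\vartheta\;h*\psi_\eta-\sin\vartheta\;h*h*\psi_\eta\big)+\big(r_{\alpha\cos\vartheta}-r_{\alpha\sin\vartheta}*h\big)*\psi_\eta .
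\end{align*}
The singular terms cancel when we add these identities. With $m$ as in \eqref{hh},
\[
F_\eta=\Big(\frac{\kappa\alpha}4\sin\vartheta\;m+r_{\alpha\cos\vartheta}-r_{\alpha\sin\vartheta}*h\Big)*\psi_\eta\qquad\text{on }\Sigma .
\]
By \eqref{rbound}, this is $O(\la z\ra^{-4})$ uniformly in $\eta$ and $t$.

For $|Y|\ge2R_0$, formula \eqref{Aformula} and an integration by parts in $z$ give
\[
F_\eta(t,Y)=\int_\Sigma\Theta_\eta(t,X)\,\partial_zK(X-Y)\cdot n(X)\,dS(X).
\]
The function $X\mapsto\partial_zK(X-Y)$ has $C^1$ norm $O(|Y|^{-3})$ on $B_{R_0}$, which we may take large enough to contain $\Gamma\times[-3,3]$. So \eqref{order1} completes the proof of \eqref{Fbound}.

To prove \eqref{initial}, use the coordinates $x=y+\xi\,n(y)/A$ near $\Gamma$. Then $Ag(x)\to a_\pm(y)\xi$ for $\pm\xi>0$. By \eqref{lower}, only a bounded range of $\xi$ contributes. Dominated convergence yields
\[
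\lim_{A\to\infty}A\int\Theta_\eta(0,x,Ag(x))\,dx=\int_\Gamma\Big(\frac1{a_+}\int_0^\infty\Theta_\eta(0,y,z)\,dz+\frac1{a_-}\int_{-\infty}^0\Theta_\eta(0,y,z)\,dz\Big)ds .
\]
The cosine term of \eqref{test} contributes $O(1)$. Since $h*\psi_\eta$ is odd, the sine term contributes
\[
\int_\Gamma\alpha\Big(\frac1{a_-}-\frac1{a_+}\Big)\sin\frac{\kappa T}4\,ds\int_0^\infty h*\psi_\eta\,dz ,
\]
and \eqref{log} gives the result.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{crease}]
By \eqref{sign} and continuity, we can choose $\alpha\geq0$ supported near $p$ such that $I<0$. The constants $C_0,C_1,C_2$ of Lemmas \ref{linear} and \ref{residual} do not depend on $\eta$. Fix $\eta$ so small that
\begin{equation}\label{eta}
\frac I\pi\log\frac1\eta+C_2+C_0C_1T\le-2 ,
\end{equation}
and write $\Theta=\Theta_\eta$, $F=F_\eta$.

Let $\|f_0-Ag\|_{L^\infty}\le\eps\le1$. The functions $\Theta(0,x,f_0(x))$ and $\Theta(0,x,Ag(x))$ both vanish unless $|Ag(x)|\le4$. By \eqref{lower}, this set has measure $O(A^{-1})$ for large $A$. Hence
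\[
A\,\big|\la\mu_{f_0}-\mu_{Ag},\Theta(0)\ra\big|\le C\eps\,\|\partial_z\Theta(0)\|_{L^\infty}.
\]
Fix $\eps$ so that the right-hand side is at most $1$.

Suppose that no $A_0$ works for this $\eps$. By Proposition \ref{form}, there are $A_j\to\infty$ and graph solutions $f_j$ on $[0,T]$, with $c=0$, such that $\|f_j(0)-A_jg\|_{L^\infty}\le\eps$. Since $\mu_j(T)\ge0$ and $\Theta(T)\ge0$, Lemma \ref{linear}(2) gives
\begin{equation}\label{final}
0\le A_j\la\mu_j(T),\Theta(T)\ra=A_j\la\mu_j(0),\Theta(0)\ra+A_j\int_0^T\la\mu_j,F\ra\,dt+o(1).
\end{equation}
By \eqref{initial} and the choice of $\eps$, the first term on the right has upper limit at most $\frac I\pi\log\frac1\eta+C_2+1$.

For the second term, write $F\le C_1w+Q$ with $Q=(|F|-C_1w)_+$. The function $Q$ is continuous on $[0,T]\times\R^3$. By \eqref{Fbound}, it vanishes on $\Sigma$ and outside $B_{2R_0}$. Given $\sigma>0$, there is thus a compact set $E\subset\R^3\setminus\Sigma$ such that $Q\le\sigma w$ outside $E$, at all times. Parts (1) and (3) of Lemma \ref{linear} yield
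\[
\limsup_{j\to\infty}A_j\int_0^T\la\mu_j,F\ra\,dt\le(C_1+\sigma)\,C_0T .
\]
Let $\sigma\to0$. By \eqref{eta}, the right-hand side of \eqref{final} has upper limit at most $-1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{convex}]
A graph solution on $[0,T]$ is also one on any shorter interval, so we may assume $4\pi<T<8\pi$. The function $g_\theta$ is a profile over the unit circle, with $\kappa=1$, $a_-=1$ and $a_+=1+\theta$. Since $\theta\sin(T/4)<0$, Theorem \ref{crease} applies.

For the last statement, let $f_0$ be the convolution of $Ag_\theta$ with a radial mollifier supported in the disc of radius $\eps/((1+\theta)A)$. Then $f_0$ is smooth, radial, convex and Lipschitz, and $\|f_0-Ag_\theta\|_{L^\infty}\le\eps$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
Again we may assume $T<8\pi$. Take $\theta=1$ and $g=\min\{g_1,2R\}$. This is a profile over the unit circle satisfying \eqref{sign}, and $g=g_1$ on $\{|x|\le R+1\}$. Mollify $Ag$ as above, with a radially nonincreasing mollifier, and subtract the constant $2AR$. For large $A$ we obtain $f_0\in C_c^\infty(\R^2)$ with the stated shape. Graph solutions are preserved by vertical translations, which only modify $c(t)$ by a bounded term. So Theorem \ref{crease} shows that $f_0$ has no graph solution on $[0,T]$.

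By \cite{CG}, this datum has a unique local solution of \eqref{M} in $H^4(\R^2)$. By Proposition \ref{form}(1), that solution is a graph solution as long as it exists. Its maximal time of existence is therefore at most $T$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN2} T. Alazard and Q.-H. Nguyen, \emph{Endpoint Sobolev theory for the Muskat equation}, Comm. Math. Phys. 397 (2023).

\bibitem{AN3} T. Alazard and Q.-H. Nguyen, \emph{Quasilinearization of the 3D Muskat equation, and applications to the critical Cauchy problem}, Adv. Math. 399 (2022).

\bibitem{BH} J. Biello and J. K. Hunter, \emph{Nonlinear Hamiltonian waves with constant frequency and surface waves on vorticity discontinuities}, Comm. Pure Appl. Math. 63 (2010).

\bibitem{Cam2} S. Cameron, \emph{Global well-posedness for the two-dimensional Muskat problem with slope less than 1}, Anal. PDE 12 (2019).

\bibitem{Cam3} S. Cameron, \emph{Global wellposedness for the 3D Muskat problem with medium size slope}, arXiv:2002.00508.

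\bibitem{CCFG} A. Castro, D. C\'ordoba, C. Fefferman and F. Gancedo, \emph{Breakdown of smoothness for the Muskat problem}, Arch. Ration. Mech. Anal. 208 (2013).

\bibitem{CCFGL} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo and M. L\'opez-Fern\'andez, \emph{Rayleigh--Taylor breakdown for the Muskat problem with applications to water waves}, Ann. of Math. 175 (2012).

\bibitem{CCGRS} P. Constantin, D. C\'ordoba, F. Gancedo, L. Rodr\'iguez-Piazza and R. M. Strain, \emph{On the Muskat problem: global in time results in 2D and 3D}, Amer. J. Math. 138 (2016).

\bibitem{CGSV} P. Constantin, F. Gancedo, R. Shvydkoy and V. Vicol, \emph{Global regularity for 2D Muskat equations with finite slope}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 34 (2017).

\bibitem{CG} D. C\'ordoba and F. Gancedo, \emph{Contour dynamics of incompressible 3-D fluids in a porous medium with different densities}, Comm. Math. Phys. 273 (2007).

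\bibitem{CGZ} D. C\'ordoba, J. G\'omez-Serrano and A. Zlato\v s, \emph{A note on stability shifting for the Muskat problem, II: From stable to unstable and back to stable}, Anal. PDE 10 (2017).

\bibitem{CL} D. C\'ordoba and O. Lazar, \emph{Global well-posedness for the 2D stable Muskat problem in $H^{3/2}$}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).

\bibitem{DLL} F. Deng, Z. Lei and F. Lin, \emph{On the two-dimensional Muskat problem with monotone large initial data}, Comm. Pure Appl. Math. 70 (2017).

\bibitem{DGN} H. Dong, F. Gancedo and H. Q. Nguyen, \emph{Global well-posedness for the one-phase Muskat problem in 3D}, arXiv:2308.14230.

\bibitem{EM} T. M. Elgindi and N. Masmoudi, \emph{$L^\infty$ ill-posedness for a class of equations arising in hydrodynamics}, Arch. Ration. Mech. Anal. 235 (2020).

\bibitem{FK} S. Fukushima and H. Kang, \emph{Spectral structure of the Neumann--Poincar\'e operator on axially symmetric functions}, arXiv:2308.00626.

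\bibitem{GL} F. Gancedo and O. Lazar, \emph{Global well-posedness for the three dimensional Muskat problem in the critical Sobolev space}, Arch. Ration. Mech. Anal. 246 (2022).

\bibitem{GGNP} E. Garc\'ia-Ju\'arez, J. G\'omez-Serrano, H. Q. Nguyen and B. Pausader, \emph{Self-similar solutions for the Muskat equation}, Adv. Math. 399 (2022).

\bibitem{Miy} Y. Miyanishi, \emph{Weyl's law for the eigenvalues of the Neumann--Poincar\'e operators in three dimensions: Willmore energy and surface geometry}, arXiv:1806.03657.

\bibitem{MR} Y. Miyanishi and G. Rozenblum, \emph{Eigenvalues of the Neumann--Poincar\'e operator in dimension 3: Weyl's law and geometry}, arXiv:1812.00582.

\bibitem{Mus} M. Muskat, \emph{Two fluid systems in porous media. The encroachment of water into an oil sand}, Physics 5 (1934).

\bibitem{Na} J. Na, \emph{Global self-similar solutions for the 3D Muskat equation}, arXiv:2411.01682.

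\end{thebibliography}

\end{document}
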